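# Global energy solutions to the planar inhomogeneous Navier–Stokes–Maxwell equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional incompressible Navier–Stokes–Maxwell system has a global weak solution for arbitrary square-integrable initial velocity and electromagnetic fields. This was open even for constant density. The density only needs to be bounded, and vacuum regions of finite area are allowed. The proof shows that the magnetic field can lose compactness only along a family of light rays of small capacity, on which the momentum equation prevents the Lorentz force from concentrating.

If the density is bounded below and the initial electromagnetic field lies in $H^s$ for some $s\in(0,1)$, then every energy solution keeps this regularity, uniformly in the speed of light. The solution is unique if $s>\frac37$. No smallness is assumed.

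## 1. Introduction

We consider a viscous conducting fluid with density $\rho$, velocity $u$ and pressure $P$, coupled to an electromagnetic field $(E,B)$ through

$$
\begin{cases}
\partial_t\rho+\operatorname{div}(\rho u)=0,\\
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)-\nu\Delta u+\nabla P=j\times B, & \operatorname{div}u=0,\\
\frac1c\partial_tE-\nabla\times B=-j,\\
\frac1c\partial_tB+\nabla\times E=0, & \operatorname{div}B=0.
\end{cases}\tag{1.1}
$$

Here $(t,x)\in\mathbb R^+\times\mathbb R^2$, vector fields have three components, and the initial data are $(\rho_0,u_0,E_0,B_0)$. The current is given by Ohm's law

$$
j=\sigma\big(cE+\Pi(u\times B)\big).\tag{1.2}
$$

We treat both of its usual forms: either $\Pi=\mathrm{Id}$, or $\Pi$ is Leray's projector $\mathbb P$ and $\operatorname{div}E=0$. The viscosity $\nu$, the conductivity $\sigma$ and the speed of light $c$ are positive constants.

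A *weak solution* on $[0,T]$ is a distributional solution of this Cauchy problem with $\rho\ge0$ and, for some finite $\Lambda$,

$$
\|\rho\|_{L^\infty L^\infty}+\|(\sqrt\rho\,u,E,B)\|_{L^\infty L^2}+\|u\|_{L^2H^1}+\|j\|_{L^2L^2}\le\Lambda.\tag{1.3}
$$

The momentum equation is tested against divergence-free fields. An *energy solution* is a weak solution on every $[0,T]$ which satisfies, for almost every $t$,

$$
\|(\sqrt\rho\,u,E,B)(t)\|_2^2+2\int_0^t\Big(\nu\|\nabla u\|_2^2+\frac1\sigma\|j\|_2^2\Big)d\tau\le\|(\sqrt{\rho_0}\,u_0,E_0,B_0)\|_2^2.\tag{1.4}
$$

### 1.1. Overview of earlier results

The inequality (1.4) gives no compactness for either factor of $j\times B$. For this reason, Leray's construction has so far required more than finite energy.

For $\rho\equiv1$, Masmoudi [Ma] proved global well-posedness for $u_0\in L^2$ and $(E_0,B_0)\in H^s$, $0<s<1$. Arsénio and Gallagher [AG] obtained bounds uniform in $c$. Fields with a logarithmic amount of regularity are treated in [IK, GIM] for small data or short times, and in the preprint [MZ] for large data.

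For variable density, Arsénio, Houamed and Said-Houari [AHS, Theorem 1.1] constructed global solutions, uniformly in $c$, under the conditions

$$
\|\rho_0-1\|_\infty\ll1,\qquad u_0\in\dot B^{-1+2/p}_{p,1},\qquad (E_0,B_0)\in H^s,\qquad 1<p<2,\quad 2-\tfrac2p\le s<1.\tag{1.5}
$$

They proved uniqueness for $s>\frac12$. Without electromagnetic field, finite-energy solutions are constructed in [Li], and their uniqueness away from vacuum is established in [HSWZ, Sk].

Existence for arbitrary data of finite energy is described as open in [Ma, AG, AHS]. Yu [Y1] recently solved a one-dimensional compressible analogue, where $H^1\subset L^\infty$, and records that the problem remains open in two and three dimensions. In [Y2], he studies compactness and defects of the Lorentz force for Maxwell's equations with a prescribed velocity.

### 1.2. Aims and main results

Our aim is to settle the planar existence problem, and to obtain the uniform bounds and the uniqueness of [AHS] without the restrictions (1.5). The data are always assumed to satisfy the divergence constraints.

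**Theorem 1.1.** *Let $u_0,E_0,B_0\in L^2(\mathbb R^2)$. Let $0\le\rho_0\in L^\infty(\mathbb R^2)$ be such that $\{\rho_0<\kappa\}$ has finite measure for some $\kappa>0$.*

(i) *The system (1.1)–(1.2) has a global energy solution.*

*Suppose in addition that $\inf\rho_0>0$ and $(E_0,B_0)\in H^s$ for some $s\in(0,1)$.*

(ii) *For each $T>0$, every energy solution satisfies*
$$
\|u\|_{L^2(0,T;L^\infty)}+\|(E,B)\|_{L^\infty(0,T;H^s)}+c\|E\|_{L^2(0,T;H^s)}\le C,
$$
*where $C$ depends on $T,\nu,\sigma,s$ and the data, but not on $c$.*

(iii) *If $s>\frac37$, the energy solution is unique, and $t^{1/2}\nabla u\in L^2(0,T;L^\infty)$ for each $T>0$.*

Part (i) is the main point, and it is new even for $\rho\equiv1$. It rests on the weak stability of the system at the level of the energy.

**Theorem 1.2.** *Let $(\rho_n,u_n,E_n,B_n)$ be weak solutions on $[0,T]$ satisfying (1.3) with the same $\Lambda$. Assume that $\rho_{0,n}\rightharpoonup\rho_0$ weakly-$*$ in $L^\infty$ and that $(u_{0,n},E_{0,n},B_{0,n})\to(u_0,E_0,B_0)$ in $L^2$. Then a subsequence converges weakly to a weak solution $(\rho,u,E,B)$ with the limiting data, and*
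$$
j_n\times B_n\to j\times B\quad\text{in }\mathcal D'((0,T)\times\mathbb R^2).
$$
*If each solution satisfies (1.4), so does the limit.*

As in [AHS], the uniform bounds lead to magnetohydrodynamics.

**Corollary 1.3.** *Fix data as in Theorem 1.1(ii), and take energy solutions with $c_n\to\infty$. Along a subsequence, $E_n\to0$ and $B_n\to B$ in $L^2_{\rm loc}$, and $(\rho_n,u_n)\rightharpoonup(\rho,u)$. The limit solves the first two equations of (1.1) with $j=\nabla\times B$, together with $\partial_tB-\sigma^{-1}\Delta B=\nabla\times(u\times B)$.*

*Remark.* Since $\dot B^{-1+2/p}_{p,1}\subset L^2$, Theorem 1.1 covers all data satisfying (1.5). The additional Besov and $L^1_t\dot W^{1,\infty}$ bounds on $u$ in [AHS] rely on the stronger hypothesis on $u_0$, and we do not revisit them. We do not prove uniqueness for $s\le\frac37$, nor the limit $c\to\infty$ for $s=0$.

### 1.3. Difficulties and strategy of proof

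**Existence of global solutions.** In Maxwell's equations, $u$ acts as a potential. It belongs to $L^2H^1$ and may be unbounded, so it can amplify waves of very high frequency by an arbitrarily large factor. We do not try to exclude this, and we do not claim that $B_n$ converges strongly. The proof has three steps.

1. A wave of high frequency is amplified according to the integral of $|u|$ along its ray. Hence $B_n$ is compact away from the rays on which this integral exceeds a threshold $M$ (Section 2).
2. These exceptional rays have capacity $O(M^{-2})$ in space-time (Section 3.1).
3. The associated capacitary cutoff can be corrected into a divergence-free test function. The momentum equation then shows that these rays carry a Lorentz force of size $O(M^{-1})$ (Section 3.2).

Removing a small exceptional set by modifying test functions is the principle of the concentration-cancellation of DiPerna and Majda [DMa], and of the capacity methods surveyed in [Ev]. Step 1 uses a wave-packet transform in the spirit of [CF]. Step 3 uses the boundedness of certain planar kernels, a fact which also underlies an inequality of Bourgain and Brezis [BB].

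**Uniform bounds.** Section 5 uses the splitting $u=v+w$ of [AHS] and the logarithmic argument of [Ma, AG]. We remove the smallness of $\rho_0-1$ by interpolating energy estimates for the linearized equation, as in [PZZ], and by decomposing the initial velocity, as in [Zh, Da].

**Uniqueness.** Section 6 compares two solutions along their particle paths, an idea taken from [Ho, DMu]. This avoids differentiating $j\times B$ in time, and a Strichartz estimate then takes us below $s=\frac12$. That $t^{1/2}\nabla u\in L^2L^\infty$ can replace $\nabla u\in L^1L^\infty$ was discovered in [HSWZ].

### 1.4. Notation

We write $\|\cdot\|_p$ for the norm of $L^p(\mathbb R^2)$, $L^qX$ for $L^q(0,T;X)$, and $\mathbb Q=\mathrm{Id}-\mathbb P$. The subscript "sol" indicates divergence-free fields. We set
$$
\mathcal W=H^1(0,T;L^2_{\rm sol})\cap L^2H^2\cap C([0,T];H^1).
$$
By (1.3), $\rho u\otimes u\in L^1L^2$ and $j\times B\in L^2L^1$. By density, every element of $\mathcal W$ vanishing at $T$ is therefore an admissible test function for the momentum equation.

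Fix a smooth, radially nonincreasing $\psi$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Put
$$
S_k=\psi(2^{-k}D),\qquad \Delta_k=S_k-S_{k-1},\qquad k'=\lfloor 7k/8\rfloor,\qquad r_k=2^{-k/32}.
$$
In Sections 2–4, implicit constants may depend on $\Lambda,T,c,\sigma,\nu$. The classical results (A1)–(A7) are stated in the appendix.

## 2. High-frequency analysis of Maxwell's system

In this section we only assume that $(u,E,B,j)$ satisfies Maxwell's equations and (1.2) on $[0,T]$, with
$$
\|u\|_{L^2H^1}+\|(E,B)\|_{L^\infty L^2}+\|j\|_{L^2L^2}\le\Lambda .
$$

The symmetric matrix $(e,b)\mapsto(-\xi\times b,\xi\times e)$ has eigenvalues $0,\pm|\xi|$, and its kernel consists of the longitudinal fields. Let $\pi_\pm(\xi)$ be the orthogonal projectors associated with $\pm|\xi|$. They are smooth for $\xi\neq0$ and homogeneous of degree zero. Set
$$
F=(\mathbb PE,B),\qquad F_0=F(0),\qquad F_\pm=\pi_\pm(D)F.
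$$
Then $F=F_++F_-$ and, for either Ohm law,

$$
(\partial_t\pm ic|D|)F_\pm=-c\,\pi_\pm(D)(j,0)=-c\sigma\,\pi_\pm(D)(c\mathbb PE+u\times B,0).\tag{2.1}
$$

Duhamel's formula and the Strichartz estimate (A3) give

$$
\|\Delta_kF\|_{L^\infty L^2}+2^{-3k/4}\|\Delta_kF\|_{L^4L^\infty}\lesssim\|\Delta_kF_0\|_2+\|\Delta_kj\|_{L^1L^2}.\tag{2.2}
$$

In particular, $\|S_kB\|_{L^4L^\infty}\lesssim2^{3k/4}$ for $k\ge0$.

### 2.1. Paralinearization of Ohm's law

**Lemma 2.1.** *Let $k\ge2$, and let $m$ be a Lipschitz symbol supported in $\{|\xi|\le2^{k+1}\}$, with $|m|\le1$. Then*
$$
\|m(D)(u\times B)-S_{k'}u\times m(D)B\|_{L^1L^2}\lesssim2^{-k/8}\big(1+2^k\|\nabla m\|_\infty\big).
$$

*Proof.* In $m(D)(\Delta_lu\times B)$ we may replace $B$ by $S_{\max(k,l)+2}B$. Hence
$$
\|m(D)((u-S_{k'}u)\times B)\|_{L^1L^2}\lesssim\sum_{l>k'}2^{-l}2^{\frac34\max(k,l)}\lesssim2^{-k/8}.
$$
For $V=S_{k'}u$, Young's inequality in Fourier variables gives
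$$
\|[m(D),V]\|_{L^2\to L^2}\lesssim\|\nabla m\|_\infty\big\||\xi|\hat V\big\|_1\lesssim2^{k'}\|\nabla m\|_\infty\|\nabla u\|_2 .
$$
Integrating in time completes the proof. ∎

**Corollary 2.2.** *If $F_0\in H^s$ and $0<s'<\min(s,\frac18)$, then $\|F\|_{L^\infty H^{s'}}\lesssim1+\|F_0\|_{H^s}$.*

*Proof.* By (2.1), Lemma 2.1 and (A1),
$$
\|\Delta_kF(t)\|_2\lesssim\|\Delta_kF_0\|_2+2^{-k/8}+\int_0^t\big(1+\sqrt k\,\|u\|_{H^1}\big)\|\Delta_kF\|_2\,d\tau.
$$
Grönwall's lemma costs a factor $e^{C\sqrt k}$, which grows more slowly than any positive power of $2^k$. ∎

### 2.2. Transport of amplitudes along rays

Let $\Omega_k$ be a maximal $r_k^2$-separated subset of the unit circle, so that $\#\Omega_k\lesssim r_k^{-2}$. An angular partition of unity gives $\Delta_k=\sum_{\omega\in\Omega_k}\Delta_\alpha$, where $\alpha=(k,\omega)$. The symbol $m_\alpha$ of $\Delta_\alpha$ satisfies $0\le m_\alpha\le1$ and $\|\nabla m_\alpha\|_\infty\lesssim2^{-k}r_k^{-2}$. It is supported in the sector
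$$
2^{k-1}\le|\xi|\le2^{k+1},\qquad \big|\xi/|\xi|-\omega\big|\le2r_k^2.
$$
These sectors have bounded overlap. Thus the numbers
$$
n_\alpha=\|\Delta_\alpha F_0\|_2+\|\Delta_\alpha j\|_{L^2L^2}
$$
satisfy $\sum_\alpha n_\alpha^2\lesssim1$. Moreover, $\|\Delta_\alpha F\|_{L^\infty L^2}\lesssim n_\alpha$ by (2.1).

Fix a real $\theta\in C_c^\infty(\{|x|<1\})$ with $\|\theta\|_2=1$, and let $\theta_k(x)=r_k^{-1}\theta(x/r_k)$. At level $k$, define
$$
\mathcal Tg(x,z)=\theta_k(x-z)g(z),\qquad\langle g\rangle(x)=\|\mathcal Tg(x,\cdot)\|_2 .
$$
Then $\|\langle g\rangle\|_2=\|g\|_2$. The Fourier transform of $\mathcal Tg$ in $(x,z)$ is

$$
\widehat{\mathcal Tg}(\zeta,\xi)=\hat\theta_k(\zeta)\,\hat g(\xi+\zeta).\tag{2.3}
$$

We introduce the amplitudes and the growth rate
$$
a_\alpha^\pm(t,y)=\langle\Delta_\alpha F_\pm(t)\rangle(y\pm ct\omega),\qquad
V_k(t,x)=c\sigma\Big(c+\sup_{|z|\le r_k}|S_{k'}u(t,x+z)|\Big).
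$$

**Lemma 2.3.** *For $k\ge2$, one has $\|\sup_ta_\alpha^\pm(t,\cdot)\|_2\lesssim n_\alpha$. Moreover, for almost every $y$ and all $t$,*

$$
\begin{aligned}
a_\alpha^\pm(t,y)\le{}& a_\alpha^\pm(0,y)+\int_0^te_\alpha^\pm(\tau,y)\,d\tau\\
&+\int_0^tV_k(\tau,y\pm c\tau\omega)\big(a_\alpha^\pm(\tau,y)+a_\alpha^\mp(\tau,y\pm2c\tau\omega)\big)d\tau,
\end{aligned}\tag{2.4}
$$

*where $e_\alpha^\pm\ge0$ and $\sum_{\omega\in\Omega_k}\|e_\alpha^\pm\|_{L^1L^2}^2\lesssim r_k^2$.*

*Proof.* Let $f=\Delta_\alpha F_\pm$ and $g=(\partial_t\pm ic|D|)f$. If $\xi+\zeta\in\operatorname{supp}m_\alpha$, then
$$
\big||\xi+\zeta|-|\xi|-\omega\cdot\zeta\big|\lesssim r_k^2|\zeta|+2^{-k}|\zeta|^2.
$$
By (2.3) and Plancherel's theorem,
$$
(\partial_t\pm c\,\omega\cdot\nabla_x\pm ic|D_z|)\mathcal Tf=\mathcal Tg+\mathcal R,\qquad
\|\mathcal R(t)\|_{L^2_{x,z}}\lesssim(r_k+2^{-k}r_k^{-2})\|f(t)\|_2\lesssim r_kn_\alpha .
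$$
The group generated by $i|D_z|$ is unitary on $L^2_z$. Integrating along a ray, we obtain

$$
a_\alpha^\pm(t,y)\le a_\alpha^\pm(0,y)+\int_0^t\big(\langle g\rangle+\|\mathcal R\|_{L^2_z}\big)(\tau,y\pm c\tau\omega)\,d\tau.\tag{2.5}
$$

The first form of the source in (2.1) gives $\|g\|_{L^1L^2}\lesssim n_\alpha$. This proves the first claim.

We now use the second form. On the support of $m_\alpha$ we have $|\pi_\pm(\xi)-\pi_\pm(\omega)|\lesssim r_k^2$. Also, the error in Lemma 2.1 for $m=m_\alpha$ is $O(2^{-k/8}r_k^{-2})=O(r_k^2)$. With (A1), this gives
$$
g=-c\sigma\,\pi_\pm(\omega)\big(c\Delta_\alpha\mathbb PE+S_{k'}u\times\Delta_\alpha B,\,0\big)+g',\qquad\|g'\|_{L^1L^2}\lesssim r_k^2(1+\sqrt k\,n_\alpha).
$$
Since $\pi_\pm(\omega)$ is a constant matrix of norm one,
$$
\langle g\rangle\le V_k\big(\langle\Delta_\alpha F_+\rangle+\langle\Delta_\alpha F_-\rangle\big)+\langle g'\rangle.
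$$
Thus (2.5) implies (2.4) with $\|e_\alpha^\pm\|_{L^1L^2}\lesssim r_kn_\alpha+r_k^2$. Squaring and summing over $\Omega_k$ gives the stated bound. ∎

### 2.3. Compactness outside exceptional tubes

The *tube* with parameters $k\ge2$, $y\in\mathbb R^2$ and $|\omega|=1$ is
$$
\{(t,x):0\le t\le T,\ |x-y-ct\omega|\le2r_k\}.
$$
We call it *$M$-exceptional* for a field $v$ if

$$
\int_0^T\sup_{|z|\le r_k}|S_{k'}v(t,y+ct\omega+z)|\,dt>M.\tag{2.6}
$$

**Proposition 2.4.** *Let $M\ge1$ and $\varepsilon>0$. There are $L,N_0,K$, depending only on $M,\varepsilon,\Lambda,T,c,\sigma$, with the following property. For each $N\ge N_0$ there is a finite union $\mathcal K$ of tubes, all $M$-exceptional for $v=u-S_Lu$, such that*
$$
\|\mathbf 1_{\mathcal K^c}(B-S_NB)\|_{L^2L^2}\le\varepsilon+K\|F_0-S_{N-1}F_0\|_2.
$$

*Proof.* The integer $L\ge1$ is chosen at the end. We take $N_0$ so large that $k'>L$ and $kr_k\le2^{-L}$ for all $k>N_0$, and we consider only such $k$. Set
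$$
h_k(t,x)=\sup_{|z|\le r_k}|S_{k'}v(t,x+z)|,\qquad b(t)=c\sigma\big(c+\|S_Lu(t)\|_\infty\big),
$$
$$
Z_\alpha^\pm=\Big\{y:\int_0^Th_k(t,y\pm ct\omega)\,dt>M\Big\}.
$$
Then $V_k\le b+c\sigma h_k$, and $\|b\|_{L^2(0,T)}\lesssim\sqrt L$ by (A1).

*Step 1: estimates on lines.* Let $\Gamma\subset\mathbb R^2$ be any line. Tile the plane by squares $R$ of side $2^{-l}$. The rescaled embedding $H^2(R)\subset L^\infty(R)$ gives
$$
\sum_R\sup_R|\Delta_lu|^2\lesssim2^{2l}\|\Delta_lu\|_2^2.
$$
The points of $\Gamma$ within distance $r_k$ of a given square form a set of length $O(r_k+2^{-l})$. Therefore
$$
\int_\Gamma\sup_{|z|\le r_k}|\Delta_lu(x+z)|^2\lesssim(r_k+2^{-l})\|\nabla\Delta_lu\|_2^2.
$$
Since $S_{k'}v=\sum_{L<l\le k'}\Delta_lu$, it follows that

$$
\|h_k(t)\|_{L^2(\Gamma)}\lesssim\big(\sqrt{kr_k}+2^{-L/2}\big)\|\nabla u(t)\|_2\lesssim2^{-L/2}\|\nabla u(t)\|_2.\tag{2.7}
$$

If $\Gamma$ is parallel to $\omega$, the inequalities of Minkowski and Chebyshev now bound the length of its exceptional part:

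$$
|Z_\alpha^\pm\cap\Gamma|\lesssim2^{-L}.\tag{2.8}
$$

*Step 2: waves travelling in opposite directions.* Put
$$
H(\tau,y)=c\sigma h_k(\tau,y\pm c\tau\omega)+b(\tau)\mathbf 1_{Z_\alpha^\mp}(y\pm2c\tau\omega),
$$
$$
J_\alpha^\pm(y)=\int_0^TH(\tau,y)\,a_\alpha^\mp(\tau,y\pm2c\tau\omega)\,d\tau.
$$
For $y$ on a line $\Gamma$ parallel to $\omega$, the Cauchy–Schwarz inequality gives
$$
J_\alpha^\pm(y)^2\le\frac1{2c}\big\|\sup_ta_\alpha^\mp\big\|_{L^2(\Gamma)}^2\int_0^TH(\tau,y)^2d\tau.
$$
By (2.7) and (2.8), $\int_\Gamma\int_0^TH^2\lesssim L2^{-L}$. Integrating over $\Gamma$, and then over all such lines, we find

$$
\|J_\alpha^\pm\|_2\lesssim\sqrt L\,2^{-L/2}n_\alpha.\tag{2.9}
$$

*Step 3: the remaining rays.* Let $\tilde a_\alpha^\pm=\mathbf 1_{(Z_\alpha^\pm)^c}\,a_\alpha^\pm$. For $y\notin Z_\alpha^\pm$, apply Grönwall's lemma to the term $c\sigma h_ka_\alpha^\pm$ in (2.4). This gives
$$
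\tilde a_\alpha^\pm(t,y)\le e^{c\sigma M}\Big(a_\alpha^\pm(0,y)+\int_0^Te_\alpha^\pm\,d\tau+J_\alpha^\pm(y)+\int_0^tb(\tau)\big(\tilde a_\alpha^\pm(\tau,y)+\tilde a_\alpha^\mp(\tau,y\pm2c\tau\omega)\big)d\tau\Big).
$$
Take $L^2$ norms in $y$, add the two signs, and apply Grönwall's lemma again, with $\int_0^Tb\lesssim\sqrt L$. Summing the squares over $\alpha$ and using Lemma 2.3 and (2.9), we get

$$
\Big(\sum_{k>N}\sum_{\omega,\pm}\|\tilde a_\alpha^\pm\|_{L^\infty L^2}^2\Big)^{1/2}\le C_Me^{C_M\sqrt L}\Big(\|F_0-S_{N-1}F_0\|_2+r_N+\sqrt L\,2^{-L/2}\Big).\tag{2.10}
$$

The constant $C_M$ does not depend on $L$ or $N$.

*Step 4: reconstruction.* Choose $N'>N$, depending on the solution, such that $\|F-S_{N'}F\|_{L^2L^2}\le\varepsilon/2$. The function $h_k(t,\cdot)$ vanishes at infinity and is bounded by $C\sqrt k\|u(t)\|_{H^1}$. By dominated convergence, each $Z_\alpha^\pm$ is bounded, so it contains a finite $r_k$-net. Let $\mathcal K$ be the union of the tubes $(k,y,\pm\omega)$ with $N<k\le N'$, $\omega\in\Omega_k$ and $y$ in the corresponding net.

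Define
$$
\gamma_\alpha^\pm(t,x)=\int_{y\notin Z_\alpha^\pm}\theta_k(y\pm ct\omega-x)^2\,dy.
$$
Then $0\le\gamma_\alpha^\pm\le1$, and $\gamma_\alpha^\pm=1$ outside $\mathcal K$ when $N<k\le N'$. Hence
$$
(S_{N'}-S_N)F=\sum_{N<k\le N'}\sum_{\omega,\pm}\gamma_\alpha^\pm\Delta_\alpha F_\pm\quad\text{on }\mathcal K^c,
\qquad
\|\gamma_\alpha^\pm\Delta_\alpha F_\pm(t)\|_2\le\|\tilde a_\alpha^\pm(t)\|_2 .
$$

The terms of this sum are almost orthogonal. Indeed, let $\tilde\Delta_\alpha$ be multipliers of the same type as $\Delta_\alpha$, on slightly larger sectors, with $\tilde\Delta_\alpha\Delta_\alpha=\Delta_\alpha$. Multiplication by $\gamma_\alpha^\pm(t)$ is the operator $\mathcal T^*\mathbf 1_G(x)\mathcal T$, where $G=(Z_\alpha^\pm)^c\pm ct\omega$. Let $\tilde\Delta_\alpha^z$ denote $\tilde\Delta_\alpha$ acting in $z$. It commutes with $\mathbf 1_G(x)$, and (2.3) shows that
$$
\|\mathcal T\tilde\Delta_\alpha-\tilde\Delta_\alpha^z\mathcal T\|_{L^2\to L^2}\lesssim2^{-k}r_k^{-2}\|\nabla\theta_k\|_2\lesssim2^{-k}r_k^{-3}.
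$$
The commutator $[\gamma_\alpha^\pm,\tilde\Delta_\alpha]$ therefore obeys the same bound. Write
$$
\gamma_\alpha^\pm\Delta_\alpha F_\pm=\tilde\Delta_\alpha(\gamma_\alpha^\pm\Delta_\alpha F_\pm)+[\gamma_\alpha^\pm,\tilde\Delta_\alpha]\Delta_\alpha F_\pm.
$$
The first terms have spectra with bounded overlap. The norms of the second terms sum to at most $C\sum_{k>N}2^{-k}r_k^{-5}\lesssim r_N$.

Consequently, $\|\mathbf 1_{\mathcal K^c}(S_{N'}-S_N)F\|_{L^2L^2}$ is bounded by the right side of (2.10), with a larger $C_M$. Choose $L$ so that $C_Me^{C_M\sqrt L}\sqrt L\,2^{-L/2}\le\varepsilon/4$, and set $K=C_Me^{C_M\sqrt L}$. Finally, enlarge $N_0$ so that $Kr_{N_0}\le\varepsilon/4$. ∎

## 3. Capacity of exceptional tubes and control of the Lorentz force

### 3.1. Construction of a cutoff

A tube of level $k$ is much wider than the scale $2^{-k'}$ on which $v$ is large. This does no harm, because planar capacity only sees the logarithm of the width.

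**Proposition 3.1.** *Let $\|v\|_{L^2H^1}\le\Lambda$ and $M\ge1$. Let $\mathcal K$ be a finite union of tubes which are $M$-exceptional for $v$. There is a smooth $\chi:[0,T]\times\mathbb R^2\to[0,1]$, equal to $1$ on $\mathcal K$, such that*

$$
\|\chi\|_{L^\infty H^1}+\|\partial_t\chi\|_{L^2L^2}\lesssim M^{-1},\qquad\|(\chi,\nabla\chi,\Delta\chi)\|_{L^\infty L^1}\lesssim M^{-2}.\tag{3.1}
$$

*The constants do not depend on the family of tubes.*

*Proof.* We may assume that the family is not empty. Denote its parameters by $(k_i,y_i,\omega_i)$, and write $x_i(t)=y_i+ct\omega_i$ and $\delta_i=r_{k_i}$.

*Step 1: kernels.* For $\lambda>0$ and $0<\delta\le1$, set
$$
\ell(\lambda)=\log(1+\lambda^{-4}),\qquad W_\delta(x)=\frac1{(|x|+\delta)(1+|x|)^4}.
$$
The function $\ell$ is decreasing. For $A\ge1$, it satisfies

$$
\ell(\lambda/A)\le A^4\ell(\lambda),\qquad\ell(\lambda/A)\le\ell(\lambda)+4\log A,\qquad\ell(\lambda^{32})\le32\,\ell(\lambda).\tag{3.2}
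$$

We claim that

$$
\int W_\delta(x-a)W_{\delta'}(x-a')\,dx\lesssim\ell(d),\qquad d=|a-a'|+\delta+\delta'.\tag{3.3}
$$

If $|a-a'|\ge1$, then at each point one of the factors is $O(d^{-5})$, and both factors have bounded $L^1$ norm. This gives (3.3). Otherwise $d\le3$, so $\ell(d)\gtrsim1$. On the disc $|x-a|\le2d$, one factor is at most $2/d$ at each point, and each factor has integral $O(d)$. The exterior of the disc contributes at most $C\int_d^\infty\lambda^{-1}(1+\lambda^4)^{-1}d\lambda\lesssim\ell(d)$.

Next, for $m\ge1$, $\Delta_mv$ is the convolution of $\nabla v$ with a kernel bounded by $C2^m(1+2^m|x|)^{-5}$. Summing over $m\le k'$ and adding $S_0v$, we obtain

$$
|S_{k'}v(a)|\lesssim\int W_{2^{-k}}(x-a)\,(|v|+|\nabla v|)(x)\,dx.\tag{3.4}
$$

*Step 2: interaction of two tubes.* Put
$$
d_{il}(t)=|x_i(t)-x_l(t)|+\delta_i+\delta_l,\qquad\bar d_{il}=\max_{[0,T]}d_{il},\qquad K_{il}=\ell(\bar d_{il}).
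$$
Then

$$
\int_0^T\ell(d_{il}(t))\,dt\lesssim K_{il}.\tag{3.5}
$$

If $\bar d_{il}\ge4cT$, this holds because $d_{il}\ge\bar d_{il}/2$. Otherwise $K_{il}\gtrsim1$. Let $t_0$ minimize $d_{il}$ on $[0,T]$. Since $x_i-x_l$ is affine, $d_{il}(t)\ge\bar d_{il}|t-t_0|/(2T)$. The second inequality in (3.2) then gives (3.5).

*Step 3: equilibrium weights.* Let $(\mu_i)$ minimize $\sum_{i,l}K_{il}\mu_i\mu_l$ among probability vectors, and let $Q>0$ be the minimum. Differentiating towards the $i$th vertex of the simplex gives

$$
\sum_lK_{il}\mu_l\ge Q\quad\text{for every }i.\tag{3.6}
$$

We show that $Q\gtrsim M^2$. Fix $t$ and vectors $z_i$ with $|z_i|\le\delta_i$. By (3.3), (3.4) and $2^{-k_i}=\delta_i^{32}$,
$$
\sum_i\mu_i|S_{k_i'}v(t,x_i+z_i)|\lesssim\|v(t)\|_{H^1}\Big(\sum_{i,l}\mu_i\mu_l\,\ell(d'_{il})\Big)^{1/2},
$$
where $d'_{il}=|x_i+z_i-x_l-z_l|+\delta_i^{32}+\delta_l^{32}$. If $|x_i-x_l|\ge2(\delta_i+\delta_l)$, then $d'_{il}\ge d_{il}/3$. Otherwise $d'_{il}\ge(d_{il}/6)^{32}$. In both cases, $\ell(d'_{il})\lesssim\ell(d_{il})$ by (3.2). Take the supremum over the $z_i$ and integrate in time. By (2.6) and (3.5), we get $M\lesssim Q^{1/2}$.

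*Step 4: the cutoff.* Define
$$
\lambda_i=\big(|x-x_i(t)|^2+\delta_i^2\big)^{1/2},\qquad U=\frac{32}Q\sum_i\mu_i\,\ell(\lambda_i).
$$
On the $i$th tube we have $\lambda_l\le2\bar d_{il}$, hence $\ell(\lambda_l)\ge K_{il}/16$. By (3.6), $U\ge2$ on $\mathcal K$.

Since $|\nabla_{t,x}\ell(\lambda_i)|\lesssim W_{\delta_i}(x-x_i(t))$, the estimates (3.3) and (3.5) give $\|\partial_tU\|_{L^2L^2}^2\lesssim Q^{-1}$. Also, $\ell(\lambda_i)=\log(1+\lambda_i^4)-\log\lambda_i^4$ is the difference of two subharmonic functions of $x$, whose Laplacians both have mass $8\pi$. Hence $\|(U,\nabla U,\Delta U)\|_{L^\infty L^1}\lesssim Q^{-1}$.

Let $\Theta$ be smooth, concave and nondecreasing on $[0,\infty)$, with $\Theta(0)=0$, $\Theta'\le1$, and $\Theta=1$ on $[2,\infty)$. Set $\chi=\Theta(U)$. In the identity
$$
\Delta\chi=\Theta'(U)\Delta U+\Theta''(U)|\nabla U|^2,
$$
the left side has integral zero and the last term is nonpositive. Thus $\|\Delta\chi\|_1\le2\|\Delta U\|_1$. Finally,
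$$
\chi\le U,\qquad|\nabla_{t,x}\chi|\le|\nabla_{t,x}U|,\qquad\|\chi\|_{H^1}^2\le\|\chi\|_1+\|\Delta\chi\|_1.
$$
Since $Q\gtrsim M^2$, this proves (3.1). ∎

### 3.2. The Lorentz force on sets of small capacity

The momentum equation now enters for the first time.

**Proposition 3.2.** *Consider a weak solution satisfying (1.3), and a smooth $\chi$ satisfying (3.1) with $M\ge1$. For every $\phi\in C_c^\infty((0,T)\times\mathbb R^2;\mathbb R^3)$,*
$$
\Big|\iint\chi\,(j\times B)\cdot\phi\Big|\lesssim_\phi M^{-1}.
$$

*Proof.* For $g\in C_c^\infty(\mathbb R^2;\mathbb R^3)$, define the divergence-free field
$$
\mathcal Sg=2\mathbb P(g_1,g_2,0)+(0,0,g_3).
$$
The factor $2$ is chosen so that

$$
\|\mathcal Sg-g\|_\infty\lesssim\|\Delta g\|_1.\tag{3.7}
$$

Indeed, the nonzero entries of $\mathcal S-\mathrm{Id}$ are $\pm(\partial_1^2-\partial_2^2)\Delta^{-1}$ and $-2\partial_1\partial_2\Delta^{-1}$. Let $\mathcal G=\frac1{8\pi}|x|^2\log|x|$ be the fundamental solution of $\Delta^2$. Then $\partial_a\partial_b\Delta^{-1}g=(\partial_a\partial_b\mathcal G)*\Delta g$, and the two kernels
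$$
(\partial_1^2-\partial_2^2)\mathcal G=\frac{x_1^2-x_2^2}{4\pi|x|^2},\qquad\partial_1\partial_2\mathcal G=\frac{x_1x_2}{4\pi|x|^2}
$$
are bounded. This proves (3.7).

Test the momentum equation with $\Phi=\mathcal S(\chi\phi)\in\mathcal W$. The operator $\mathcal S$ is bounded on $L^2$ and commutes with derivatives. By (3.1),
$$
\Big|\iint(j\times B)\cdot\Phi\Big|\le\|\rho u\|_{L^2L^2}\|\partial_t\Phi\|_{L^2L^2}+\|\rho u\otimes u-\nu\nabla u\|_{L^1L^2}\|\nabla\Phi\|_{L^\infty L^2}\lesssim_\phi M^{-1}.
$$
On the other hand, (3.7) and (3.1) give $\|\Phi-\chi\phi\|_{L^\infty L^\infty}\lesssim_\phi M^{-2}$. Since $\|j\times B\|_{L^1L^1}\lesssim1$, the result follows. ∎

## 4. Weak stability and existence of global solutions

### 4.1. The fluid terms

The next lemma is a variant of the compactness results in [Li, Chapter 2].

**Lemma 4.1.** *Let $(\rho_n,u_n)$ solve the continuity equation, with $\rho_n\ge0$ and $\operatorname{div}u_n=0$. Assume that $\rho_n\rightharpoonup\rho$ weakly-$*$ in $L^\infty$, that $u_n\rightharpoonup u$ in $L^2H^1$, and that $\sqrt{\rho_n}u_n$ is bounded in $L^\infty L^2$. Assume also that, for each $\phi$ in a dense subset of $L^2_{\rm sol}$, the derivative $\frac d{dt}\int\rho_nu_n\cdot\phi$ is bounded in $L^2(0,T)$ for large $n$. Then $\rho_nu_n\rightharpoonup\rho u$ in $L^2L^2$, and $\rho_nu_n\otimes u_n\rightharpoonup\rho u\otimes u$ in $L^2L^{4/3}$.*

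*Proof.* The two sequences are bounded in these spaces, so it suffices to identify their limits. By the continuity equation and Ascoli's theorem, $\rho_n\to\rho$ in $L^2H^{-1}_{\rm loc}$. This gives the first limit. The last hypothesis gives, in the same way, $\mathbb P(\rho_nu_n)\to\mathbb P(\rho u)$ in $L^2H^{-1}_{\rm loc}$.

Let $w_n=u_n-u$ and $0\le\beta\in C_c^\infty(\mathbb R^2)$. Since $\mathbb Qw_n=0$,
$$
\iint\beta\rho_n|w_n|^2=\iint\mathbb P(\rho_nu_n)\cdot\beta w_n-\iint\rho_nw_n\cdot\beta u+\iint\rho_nu_n\cdot[\mathbb Q,\beta]w_n.
$$
The first two terms tend to zero. The third is $O(\|\nabla\beta\|_2)$ by (A4). In the plane, we can take $\beta=1$ on any given ball with $\|\nabla\beta\|_2$ arbitrarily small. Hence $\sqrt{\rho_n}w_n\to0$ in $L^2L^2_{\rm loc}$. The second limit follows from $\rho_nu_n\otimes u_n=\rho_nw_n\otimes u_n+u\otimes\rho_nu_n$. ∎

### 4.2. Proof of Theorem 1.2

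Extract weak limits $(\rho,u,E,B,j)$. The momentum equation shows that Lemma 4.1 applies. By Faraday's equation and Ascoli's theorem, $B_n\to B$ in $C([0,T];L^2_{\rm weak})$, hence in $L^2H^{-1}_{\rm loc}$. Thus $u_n\times B_n\rightharpoonup u\times B$ in $L^2L^{4/3}$, and (1.2) passes to the limit. So does (1.4), by lower semicontinuity after integration against a nonnegative function of time. Only the Lorentz force remains.

Fix $\phi\in C_c^\infty((0,T)\times\mathbb R^2;\mathbb R^3)$ and $M\ge1$. Apply Proposition 2.4 to each solution with $\varepsilon=M^{-1}$. The constants $K$ and $N_0$ do not depend on $n$. Since the initial fields converge in $L^2$, there is $N\ge N_0$ such that
$$
K\sup_n\|F_{0,n}-S_{N-1}F_{0,n}\|_2+\|B-S_NB\|_{L^2L^2}\le M^{-1}.
$$
Proposition 3.1 then provides cutoffs $\chi_n$ which satisfy (3.1) uniformly in $n$, and for which
$$
\|(1-\chi_n)(B_n-S_NB_n)\|_{L^2L^2}\le2M^{-1}.
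$$
We have $S_NB_n\to S_NB$ pointwise and boundedly. Moreover,
$$
\|\chi_nB\|_{L^2L^2}\le M^{1/2}\|\chi_n\|_{L^2L^2}+\|B\mathbf 1_{|B|>M^{1/2}}\|_{L^2L^2}.
$$
Combining these facts, we obtain
$$
\limsup_n\|(1-\chi_n)B_n-B\|_{L^2(\operatorname{supp}\phi)}\lesssim\epsilon_M,\qquad\epsilon_M=M^{-1/2}+\|B\mathbf 1_{|B|>M^{1/2}}\|_{L^2L^2}.
$$

Now write
$$
j_n\times B_n-j\times B=\chi_n\,j_n\times B_n+j_n\times\big((1-\chi_n)B_n-B\big)+(j_n-j)\times B,
$$
and test against $\phi$. The first term is $O(M^{-1})$ by Proposition 3.2. The second has upper limit $O(\epsilon_M)$ in absolute value. The third tends to zero. Letting $M\to\infty$ proves that $j_n\times B_n\to j\times B$ in distributions.

Since these forces are bounded in $L^2L^1$, the convergence extends to test functions which do not vanish at $t=0$. ∎

### 4.3. Proof of Theorem 1.1(i)

*Step 1: regular data.* Suppose first that $\rho_0$ is also Lipschitz with $\inf\rho_0>0$, and that $E_0,B_0\in H^1$. Let $\mathcal V_n$ be increasing finite-dimensional spaces of divergence-free $C_c^\infty$ fields, whose union is dense in $H^2_{\rm sol}$.

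Given $u\in C([0,T];\mathcal V_n)$, we solve the continuity equation by characteristics. We also solve Maxwell's equations with (1.2) exactly, as a bounded perturbation of a unitary group on $L^2$. On each interval $[0,t]$, the resulting $\rho\in L^\infty$ and $(E,B,j)\in L^2$ are locally Lipschitz functions of $u|_{[0,t]}$. Picard iteration therefore gives a local solution $u_n$, with values in $\mathcal V_n$, of
$$
\int\rho_n(\partial_tu_n+u_n\cdot\nabla u_n)\cdot\phi+\nu\int\nabla u_n:\nabla\phi=\int(j_n\times B_n)\cdot\phi\qquad(\phi\in\mathcal V_n),
$$
where $u_n(0)\to u_0$ in $L^2$. Taking $\phi=u_n$ and adding the energy identity for Maxwell's equations gives (1.4) with equality. So the approximate solutions are global and satisfy (1.3) uniformly.

By Corollary 2.2, $B_n$ is bounded in $L^\infty H^{1/10}$. With Faraday's equation, this makes it compact in $L^2L^2_{\rm loc}$, so the Lorentz force converges. The other terms, and (1.4), pass to the limit as in the first paragraph of Section 4.2. A diagonal extraction in $T$ gives a global energy solution.

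*Step 2: general data.* Let $J_n$ be mollifiers with nonnegative kernels. Apply Step 1 to the data
$$
\rho_{0,n}=J_n\rho_0+\tfrac1n,\qquad u_{0,n}=u_0,\qquad(E_{0,n},B_{0,n})=J_n(E_0,B_0).
$$
We have $(\kappa-\rho_{0,n})_+\le J_n(\kappa-\rho_0)_+$. By (A5), the sets $\{\rho_n(t)<\kappa/2\}$ thus have measure at most $m_0=2|\{\rho_0<\kappa\}|$. Hence
$$
\|u_n\|_2^2\le\tfrac2\kappa\|\sqrt{\rho_n}u_n\|_2^2+m_0^{1/2}\|u_n\|_4^2\le\tfrac2\kappa\|\sqrt{\rho_n}u_n\|_2^2+Cm_0^{1/2}\|u_n\|_2\|\nabla u_n\|_2.
$$
Together with (1.4), this gives (1.3) uniformly in $n$, for each $T$. Theorem 1.2 and a diagonal extraction complete the proof. ∎

## 5. Propagation of regularity, uniformly in the speed of light

From now on, $0<\underline\rho\le\rho_0\le\bar\rho$. Fix a weak solution. By (A5), $\underline\rho\le\rho\le\bar\rho$, so that $u\in L^\infty L^2\cap L^2H^1\subset L^4L^4$.

### 5.1. The linearized momentum equation

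Consider

$$
\partial_t(\rho w)+\operatorname{div}(\rho u\otimes w)-\nu\Delta w+\nabla P_w=f,\qquad\operatorname{div}w=0,\qquad w(0)=w_0.\tag{5.1}
$$

For $w\in\mathcal W$, the first two terms equal $\rho(\partial_tw+u\cdot\nabla w)$.

**Lemma 5.1.** *The following statements hold, with constants depending only on $T,\nu,s,\underline\rho,\bar\rho$ and $\|u\|_{L^4L^4}$.*

(a) *If $w_0\in H^1_{\rm sol}$ and $f\in L^2L^2$, there is a solution with $\|w\|_{\mathcal W}\lesssim\|w_0\|_{H^1}+\|f\|_{L^2L^2}$. The same holds on every subinterval of $[0,T]$, with the same constant.*

(b) *If $w_0\in L^2_{\rm sol}$ and $f\in L^2H^{-1}$, there is a unique weak solution in $L^\infty L^2\cap L^2H^1$. It belongs to $C([0,T];L^2)$, and its norm is $O(\|w_0\|_2+\|f\|_{L^2H^{-1}})$.*

(c) *If $w_0=0$ and $0<s<1$, then $\|w\|_{L^\infty H^s\cap L^2H^{1+s}}\lesssim\|f\|_{L^2H^{s-1}}$.*

(d) *If $f=0$ and $0<\tau<T$, then $\|w\|_{L^2L^\infty}+\tau^{1/4}\|w\|_{L^4(\tau,T;L^\infty)}\lesssim\|w_0\|_2$.*

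*Proof.* (a) Multiply the nonconservative form of (5.1) by $\partial_tw$, and estimate $\Delta w$ by applying $\mathbb P$ to the equation. Since $\|u\cdot\nabla w\|_2^2\lesssim\|u\|_4^2\|\nabla w\|_2\|\Delta w\|_2$, we get
$$
\frac d{dt}\|\nabla w\|_2^2+C^{-1}\|(\partial_tw,\Delta w)\|_2^2\le C\|f\|_2^2+C\|u\|_4^4\|\nabla w\|_2^2.
$$
This gives the a priori bound. It does not use the continuity equation, so it also holds for the coefficients $(1-\lambda+\lambda\rho,\lambda u)$, $0\le\lambda\le1$. Existence follows by the method of continuity, starting from the Stokes system.

(b) Solutions in $\mathcal W$ satisfy $\frac12\frac d{dt}\|\sqrt\rho w\|_2^2+\nu\|\nabla w\|_2^2=\langle f,w\rangle$. Existence, continuity and the bound follow by density.

For $g\in L^2L^2$, part (a) with time reversed provides $z\in\mathcal W$ such that
$$
-\rho(\partial_tz+u\cdot\nabla z)-\nu\Delta z+\nabla P_z=g,\qquad z(T)=0.
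$$
Testing any weak solution of (5.1) with $z$ gives

$$
\iint w\cdot g=\int\rho_0w_0\cdot z(0)+\int_0^T\langle f,z\rangle\,dt.\tag{5.2}
$$

This proves uniqueness.

(c) Interpolate the linear map $f\mapsto w$ between (a) and (b).

(d) By (b), there is $t_1\in(0,\tau)$ with $\|w(t_1)\|_{H^1}\lesssim\tau^{-1/2}\|w_0\|_2$. Then (a) gives

$$
\|w\|_{L^2(\tau,T;H^2)}\lesssim\tau^{-1/2}\|w_0\|_2.\tag{5.3}
$$

The $L^4L^\infty$ bound follows from (A1).

Equip $L^2_{\rm sol}$ with the scalar product $\int\rho_0\,a\cdot b$. Let $A$ be the self-adjoint operator on this space whose quadratic form is $\|\cdot\|_{H^1}^2$. For $l\in\mathbb Z$, set $w_{0,l}=\mathbf 1_{[4^l,4^{l+1})}(A)w_0$ and $b_l=\|w_{0,l}\|_2$. Then
$$
\sum_lb_l^2\lesssim\|w_0\|_2^2,\qquad\|w_{0,l}\|_{H^1}\lesssim2^lb_l,\qquad\Big|\int\rho_0w_{0,l}\cdot z\Big|\lesssim2^{-l}b_l\|z\|_{H^1}\quad(z\in H^1_{\rm sol}).
$$
Let $w_l$ be the solution with datum $w_{0,l}$, and let $I_k=[4^{-k}T,4^{1-k}T]$ for $k\ge1$. By (b) and (5.2), and then by (a) and (5.3),
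$$
\|w_l\|_{L^2(I_k;L^2)}\lesssim2^{-\max(k,l)}b_l,\qquad\|w_l\|_{L^2(I_k;H^2)}\lesssim2^{\min(k,l)}b_l.
$$
By (A1), $\|w_l\|_{L^2(I_k;L^\infty)}\lesssim2^{-|k-l|/2}b_l$. Sum over $l$, take the $\ell^2$ norm in $k$, and apply Young's inequality. ∎

### 5.2. Proof of Theorem 1.1(ii)

We first work with $c$ fixed, using only (1.3). Corollary 2.2 and (A2) give $j\times B\in L^2H^{s'-1}$ for some $s'>0$. By Lemma 5.1(b), $u=v+w$, where $v$ solves (5.1) with datum $u_0$ and no force, and $w$ solves (5.1) with datum zero and force $j\times B$. Parts (c) and (d) give $u\in L^2L^\infty$.

By (A2), the linear Maxwell–Ohm system with this coefficient $u$ is well posed both in $L^2$ and in $H^s$. Hence $(E,B)\in C([0,T];H^s)$, $j\in L^2H^s$, and

$$
\frac d{dt}\|(E,B)\|_{H^s}^2+\sigma c^2\|E\|_{H^s}^2\le C_s\sigma\|u\|_{L^\infty\cap H^1}^2\|B\|_{H^s}^2.\tag{5.4}
$$

We now use (1.4), and all constants in the rest of the proof are independent of $c$. The norms $\|j\|_{L^2L^2}$, $\|(v,w)\|_{L^2H^1}$ and $\|v\|_{L^2L^\infty}$ are bounded by such constants. Let
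$$
y(t)=e+\sup_{[0,t]}\|(E,B)\|_{H^s}^2.
$$
Lemma 5.1(c) and (A2) give $\|w\|_{L^2(0,t;H^{1+s})}^2\lesssim y(t)$. By (A1) and Bernstein's inequality,
$$
\|w\|_\infty\lesssim\sqrt m\,\|w\|_{H^1}+2^{-ms}\|w\|_{H^{1+s}}\qquad(m\ge1).
$$
Take $m=\lceil s^{-1}\log_2y(t)\rceil$ and insert this in (5.4). For $t_0<t$, we obtain
$$
\log y(t)\le\log y(t_0)+C+C\|w\|_{L^2(t_0,t;H^1)}^2\log y(t).
$$
Divide $[0,T]$ into a bounded number of intervals on which the coefficient of $\log y(t)$ on the right is at most $\frac12$. Iterating bounds $y(T)$, and hence $\|u\|_{L^2L^\infty}$. Then (5.4) bounds $c\|E\|_{L^2H^s}$. ∎

*Proof of Corollary 1.3.* By (ii), $E_n\to0$ in $L^2H^s$ and $\partial_tB_n=-\nabla\times(c_nE_n)$ is bounded in $L^2H^{s-1}$. Since $B_n$ is bounded in $L^\infty H^s$, it is compact in $L^2L^2_{\rm loc}$. Ampère's equation gives $j_n\rightharpoonup\nabla\times B$. We pass to the limit in $\partial_tB_n=\nabla\times(u_n\times B_n-\sigma^{-1}j_n)$ and, using Lemma 4.1, in the fluid equations. ∎

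## 6. Time-weighted estimates and uniqueness

In this section $s>\frac37$. Constants may depend on $c$ and on the solutions, and (1.4) is not used. We write $f=j\times B$ and $\dot u=\partial_tu+u\cdot\nabla u$.

### 6.1. Lipschitz bound on the velocity field

**Proposition 6.1.** *There is $p\in(2,3)$, depending only on $s,\nu,\underline\rho,\bar\rho$, such that every weak solution satisfies*
$$
t^{1/2}\nabla u\in L^2L^\infty,\qquad t^{1/2}f\in L^2L^p,\qquad t^{1-1/p}(\dot u,\nabla^2u,\nabla P)\in L^2L^p.
$$

*Proof.* Let $\tau=2^{-n}T$ with $n\ge1$, and let $I_\tau=[\tau/4,2\tau]$.

*Step 1: the force.* Since $j\in L^2H^s$, interpolating the two bounds in (2.2) gives $\|\Delta_kB\|_{L^7L^{14/3}}\lesssim2^{(3/7-s)k}$. Hence $B\in L^7L^{14/3}$.

In the splitting $u=v+w$, Lemma 5.1(c) gives $w\in L^3H^{s+2/3}\subset L^3L^\infty$. Lemma 5.1(d) then yields $\|u\|_{L^3(I_\tau;L^\infty)}\lesssim\tau^{-1/6}$. By (1.2) and Sobolev's embedding, $\|j\|_a\lesssim1+\|u\|_\infty$ for $2\le a\le\frac2{1-s}$. Since $\frac{1-s}2+\frac3{14}<\frac12$, Hölder's inequality gives

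$$
\|f\|_{L^2(I_\tau;L^p)}\lesssim\tau^{-1/6}\tag{6.1}
$$

for all $p\ge2$ close enough to $2$. This proves the assertion on $f$.

*Step 2: maximal regularity near $p=2$.* We use the perturbation argument of Meyers [Me]. Let $\mathcal Lg=\bar\rho\,\partial_th$, where $h$ solves $\bar\rho\,\partial_th-\nu\Delta h=\mathbb Pg$ with zero datum. Testing with $\partial_th$ shows that $\mathcal L$ has norm at most $1$ on $L^2L^2$. It is bounded on $L^2L^4$ by (A6). By interpolation, we can fix $p\in(2,3)$ for which (6.1) holds and $(1-\underline\rho/\bar\rho)\|\mathcal L\|_{L^2L^p\to L^2L^p}<1$.

Suppose that $h\in\mathcal W$ has zero datum and solves $\rho\partial_th-\nu\Delta h+\nabla P_h=g$, with $g\in L^2(L^2\cap L^p)$. Then
$$
\bar\rho\,\partial_th=\mathcal L\big((1-\rho/\bar\rho)\bar\rho\,\partial_th+g\big).
$$
The corresponding Neumann series converges both in $L^2L^2$ and in $L^2L^p$. Hence, uniformly in the time interval,

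$$
\|(\partial_th,\nabla^2h)\|_{L^2L^p}\lesssim\|g\|_{L^2L^p}.\tag{6.2}
$$

*Step 3: localization in time.* Put $g_\tau=\|u\|_{L^2(I_\tau;H^1)}+\tau^{1/3}$, so that $\sum_\tau g_\tau^2<\infty$. Apply Lemma 5.1(a), starting from a time in $(\tau/4,\tau/2)$ at which $\|u\|_{H^1}\lesssim\tau^{-1/2}g_\tau$. With (6.1), this gives
$$
\|u\|_{\mathcal W(\tau/2,2\tau)}\lesssim\tau^{-1/2}g_\tau.
$$
Let $\bar u=S_mu(\tau/2)$, where $2^m\simeq\tau^{-1/2}$. On $[\tau/2,2\tau]$ we then have $\|u-\bar u\|_{L^\infty L^2}\lesssim g_\tau$. On the same interval, (A1) and Bernstein's inequality give
$$
\|u-\bar u\|_{L^\infty L^p}+\tau\|\nabla^2\bar u\|_p\lesssim\tau^{\frac1p-\frac12}g_\tau,\qquad\|u\|_{L^4L^\infty}\lesssim\tau^{-\frac14},\qquad\|\nabla u\|_{L^4L^p}\lesssim\tau^{\frac1p-\frac34}g_\tau.
$$
Take a cutoff $\vartheta(t)$ with $\vartheta(\tau/2)=0$, $\vartheta=1$ on $[\tau,2\tau]$ and $|\vartheta'|\lesssim\tau^{-1}$. Apply (6.2) to $h=\vartheta(u-\bar u)$, whose source is
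$$
\vartheta(f-\rho u\cdot\nabla u+\nu\Delta\bar u)+\rho\vartheta'(u-\bar u).
$$
Using the equation to recover $\nabla P$, we obtain
$$
\|(\dot u,\nabla^2u,\nabla P)\|_{L^2(\tau,2\tau;L^p)}\lesssim\tau^{\frac1p-1}g_\tau.
$$
Morrey's inequality at scale $\sqrt\tau$ reads $\|\nabla u\|_\infty\lesssim\tau^{-1/2}\|\nabla u\|_2+\tau^{1/2-1/p}\|\nabla^2u\|_p$. It gives $\|\nabla u\|_{L^2(\tau,2\tau;L^\infty)}\lesssim\tau^{-1/2}g_\tau$. Summing the squares of the weighted bounds over $\tau$ completes the proof. ∎

### 6.2. Proof of Theorem 1.1(iii)

Take two weak solutions with the same data, indexed by $1$ and $2$, and write $\delta a=a_1-a_2$. Let $p$ be as above, and define $q$ by $\frac1p+\frac1q=\frac12$. Time norms are now taken on $(0,T_0)$ with $T_0\le1$. The symbol $o(1)$ denotes a quantity which tends to zero with $T_0$. Flows, Jacobian matrices and adjugates involve only horizontal components.

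*Step 1: the comparison map.* Let $X_i(t)$ be the flows given by (A5), and set
$$
\Psi(t)=X_2(t)\circ X_1(t)^{-1}=\mathrm{id}+\eta(t),\qquad g^\Psi=g\circ\Psi,\qquad z=u_1-u_2^\Psi,\qquad D_t=\partial_t+u_1\cdot\nabla.
$$
The map $\Psi$ preserves measure, and
$$
\rho_1=\rho_2^\Psi,\qquad D_t\eta=-z,\qquad D_t(u_2^\Psi)=\dot u_2^\Psi,\qquad\|\eta(t)\|_\infty\lesssim\sqrt t.
$$
Since $u_i\in C([0,T];L^2)$, it follows that $\|z(t)\|_2\to0$ as $t\to0$.

By Proposition 6.1 and the Cauchy–Schwarz inequality,

$$
\exp\int_\tau^t\big(\|\nabla u_1\|_\infty+\|\nabla u_2\|_\infty\big)\le e^{C\sqrt{\log(t/\tau)}}\lesssim(t/\tau)^{1/4}.\tag{6.3}
$$

Define $\Psi^\tau=\mathrm{id}+\eta^\tau$ in the same way as $\Psi$, but with the bi-Lipschitz flows started at time $\tau>0$. Then $\|\Psi(t)-\Psi^\tau(t)\|_\infty\lesssim(t/\tau)^{1/4}\sqrt\tau$, which tends to zero with $\tau$. Differentiating $D_t\eta^\tau=u_2\circ\Psi^\tau-u_1$ and using (6.3), we get
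$$
\|\nabla\eta^\tau(t)\|_2\lesssim\int_\tau^t(t/t')^{1/4}\big(\|\nabla u_1\|_2+\|\nabla u_2\|_2\big)dt'\lesssim\sqrt t.
$$
Hence $\mathcal N(t):=\|\nabla\eta(t)\|_2\lesssim\sqrt t$.

Because $\Psi$ preserves measure, the chain rule $\nabla(g^\Psi)=(\nabla g)^\Psi(\mathrm{Id}+\nabla\eta)$ extends by mollification to all $g$ with $\nabla g\in L^p$. In particular, $\nabla z\in L^2L^2$.

Now integrate $D_t\nabla\eta=-\nabla z-\nabla\eta\nabla u_1$ from time $\tau$, and let $\tau\to0$. By (6.3),
$$
\mathcal N(t)\lesssim\int_0^t(t/t')^{1/4}\|\nabla z(t')\|_2\,dt'.
$$
The Cauchy–Schwarz inequality, Hardy's inequality and interpolation give, in turn, the three bounds

$$
\|t^{-1/2}\mathcal N\|_{L^\infty}+\|t^{-1}\mathcal N\|_{L^2}+\|t^{1/p-1}\mathcal N\|_{L^q}\lesssim\|\nabla z\|_{L^2L^2}.\tag{6.4}
$$

*Step 2: the gradient part of $z$.* Write $z=\zeta+G$ with $\zeta=\mathbb Pz$, and let
$$
Y=\|\zeta\|_{L^\infty L^2}+\|\nabla\zeta\|_{L^2L^2}<\infty.
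$$
By (A1), $\|\zeta\|_{L^4L^4}+\|\zeta\|_{L^pL^q}\lesssim Y$. The chain rule gives $\|\nabla G\|_2=\|\operatorname{div}z\|_2\lesssim\|\nabla u_2\|_\infty\mathcal N$. By (6.4), $\|\nabla G\|_{L^2L^2}=o(1)\|\nabla z\|_{L^2L^2}$. So $\|\nabla z\|_{L^2L^2}\le2Y$ when $T_0$ is small.

If $\varphi$ is a stream function of $u_2$, then $\operatorname{adj}(\nabla\Psi)u_2^\Psi=\nabla^\perp(\varphi^\Psi)$ is divergence-free. The adjugate is linear in dimension two. Therefore
$$
G=\mathbb QR,\qquad R=\operatorname{adj}(\nabla\eta)\,u_2^\Psi.
$$
Thus $\|G\|_{L^2L^2}\lesssim\|u_2\|_{L^2L^\infty}\sup\mathcal N\lesssim Y$, and $\|z\|_{L^2L^q}\lesssim\|z\|_{L^2H^1}\lesssim Y$. Since $D_t\eta=-z$ and $|\delta u|\le|z|+\|\nabla u_2\|_\infty|\eta|$, we deduce

$$
\|\eta(t)\|_q\lesssim\sqrt t\,Y,\qquad\|\delta u\|_{L^2L^q}\lesssim Y.\tag{6.5}
$$

As $G$ is a gradient and $G-R$ is divergence-free, a direct computation gives

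$$
\begin{gathered}
D_tG=\mathbb Q\big(D_tR+(G-R)\cdot\nabla u_1\big)-\mathbb P\big((\nabla u_1)^TG\big),\\
|D_tR|\lesssim\big(|\nabla z|+|\nabla u_1||\nabla\eta|\big)|u_2^\Psi|+|\nabla\eta||\dot u_2^\Psi|.
\end{gathered}\tag{6.6}
$$

*Step 3: the Lorentz forces.* Maxwell's equations give $\|(\delta E,\delta B)\|_{L^\infty L^2}\le c\sqrt{T_0}\|\delta j\|_{L^2L^2}$. Ohm's law gives
$$
\|\delta j\|_{L^2L^2}\lesssim\big(1+\|u_2\|_{L^2L^\infty}\big)\|(\delta E,\delta B)\|_{L^\infty L^2}+\|\delta u\|_{L^2L^q}\|B_1\|_{L^\infty L^p}.
$$
Since $H^s\subset L^p$, it follows from (6.5) that, for small $T_0$,

$$
\|\delta j\|_{L^2L^2}+\|(\delta E,\delta B)\|_{L^\infty L^2}\lesssim Y.\tag{6.7}
$$

Write $\delta f=\delta j\times B_1+j_2\times\delta B$, and recall that $j_2\in L^2L^p$. We get
$$
\Big|\iint\delta f\cdot\zeta\Big|\lesssim Y\|\zeta\|_{L^2L^q}\lesssim T_0^{1/q}Y^2.
$$
By preservation of measure, (A7) and (6.5),
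$$
\Big|\iint(f_2-f_2^\Psi)\cdot\zeta\Big|=\Big|\iint f_2^\Psi\cdot(\zeta^\Psi-\zeta)\Big|\lesssim\int\|f_2\|_p\|\eta\|_q\|\nabla\zeta\|_2\,dt\lesssim\|t^{1/2}f_2\|_{L^2L^p}Y^2.
$$
Both right sides are $o(1)Y^2$, and both bounds hold on any subinterval of $(0,T_0)$.

*Step 4: the energy estimate.* Compose the second momentum equation with $\Psi$, and subtract it from the first. By the chain rule,
$$
\rho_1D_t\zeta-\nu\Delta z+\nabla(P_1-P_2^\Psi)=\nu\operatorname{div}\big((\nabla u_2)^\Psi\nabla\eta\big)-\rho_1D_tG+\mathcal E+f_1-f_2^\Psi,
$$
where $|\mathcal E|\lesssim(|\nabla^2u_2|+|\nabla P_2|)^\Psi|\nabla\eta|$.

We test this equation with $\zeta$ on $[\tau,t]$. This is legitimate, since on that interval the flow of $u_1$ is bi-Lipschitz and, by (6.6),
$$
D_t\zeta\in L^2L^2+L^{4/3}L^{4/3}+L^{p'}L^{q'},
$$
where $p',q'$ are the conjugate exponents. We have $\int\nabla z:\nabla\zeta=\|\nabla\zeta\|_2^2$ and $\|G\|_{4/3}\lesssim\|R\|_{4/3}\lesssim\mathcal N\|u_2\|_4$. Letting $\tau\to0$ and using (6.6) and Step 3, we obtain
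$$
\begin{aligned}
Y^2\lesssim{}&\int_0^{T_0}\|\nabla u_2\|_\infty\,\mathcal N\,\|\nabla\zeta\|_2\,dt+\int_0^{T_0}\big(\|\nabla z\|_2+\|\nabla u_1\|_\infty\mathcal N\big)\|u_2\|_4\|\zeta\|_4\,dt\\
&+\int_0^{T_0}\mathcal N\,\|(\dot u_2,\nabla^2u_2,\nabla P_2)\|_p\|\zeta\|_q\,dt+o(1)Y^2.
\end{aligned}
$$
By (6.4) and Proposition 6.1, the three integrals are bounded by
$$
C\Big(\|t^{1/2}\nabla u_2\|_{L^2L^\infty}+\|u_2\|_{L^4L^4}+\|t^{1-1/p}(\dot u_2,\nabla^2u_2,\nabla P_2)\|_{L^2L^p}\Big)Y^2=o(1)Y^2.
$$
Hence $Y=0$ for small $T_0$. By (6.5) and (6.7), $\Psi=\mathrm{id}$ and the two solutions agree on $[0,T_0]$.

Finally, $u_i$ is continuous in $L^2$, $(E_i,B_i)$ is continuous in $H^s$, and $\rho_i$ is weakly continuous. If the maximal interval of agreement had a finite endpoint, the solutions would agree there and the argument could be restarted. They therefore agree for all times. ∎

## Appendix. Classical estimates

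All statements concern $\mathbb R^2$.

**(A1)** (Bernstein and Gagliardo–Nirenberg inequalities [BCD].) For $k\ge1$ and $2\le q<\infty$,
$$
\|S_kg\|_\infty\lesssim\sqrt k\,\|g\|_{H^1},\qquad\|g\|_\infty^2\lesssim\|g\|_2\|g\|_{H^2},\qquad\|g\|_q\lesssim\|g\|_2^{2/q}\|\nabla g\|_2^{1-2/q}.
$$

**(A2)** (Product laws [BCD, AG].) For $0<s<1$,
$$
\|ab\|_{H^s}\lesssim\|a\|_{L^\infty\cap H^1}\|b\|_{H^s},\qquad\|ab\|_{H^{s-1}}\lesssim\|a\|_2\|b\|_{H^s}.
$$

**(A3)** (Strichartz estimate [KT].) $\|e^{\pm it|D|}\Delta_kg\|_{L^4(\mathbb R;L^\infty)}\lesssim2^{3k/4}\|\Delta_kg\|_2$.

**(A4)** (Commutator estimate [CRW].) $\|[\mathbb Q,\beta]\|_{L^2\to L^2}\lesssim\|\beta\|_{\rm BMO}\lesssim\|\nabla\beta\|_2$.

**(A5)** (Transport theory [DL].) A divergence-free field $u\in L^2H^1$ has a unique measure-preserving flow $X(t)$, defined and invertible almost everywhere. The unique bounded solution of the continuity equation is given by $\rho(t)\circ X(t)=\rho_0$.

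**(A6)** (Maximal regularity [LR, Chapter 7].) If $\partial_th-\Delta h=g$ and $h(0)=0$, then $\|(\partial_th,\nabla^2h)\|_{L^2L^p}\le C_p\|g\|_{L^2L^p}$ for $1<p<\infty$, uniformly in $T$.

**(A7)** (Pointwise inequality [Ha].) Let $g\in H^1$, and let $\mathcal M$ be the Hardy–Littlewood maximal operator, which is bounded on $L^2$. For $x,y$ outside a null set,
$$
|g(x)-g(y)|\lesssim|x-y|\big(\mathcal M|\nabla g|(x)+\mathcal M|\nabla g|(y)\big).
$$
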